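\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HCn}{{\rm H}_\C^n}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\title{Cocompact complex hyperbolic reflection groups\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geqslant 2$ we exhibit a cocompact lattice in ${\rm PU}(n,1)$ which is generated by complex reflections. It is the unitary group of a unimodular Hermitian form over $\Z[e^{2\pi i/5}]$. As an application, we obtain cocompact discrete groups generated by real reflections in every dimension. Thus Vinberg's dimension bound for compact Coxeter polytopes has no complex hyperbolic counterpart.
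\end{abstract}

\section{Introduction}
Reflections are the oldest tool for building lattices in real hyperbolic space, but they only work in low dimensions. By a theorem of Vinberg \cite{V}, no cocompact discrete group of isometries of ${\rm H}^n_{\mathbb R}$ is generated by reflections when $n\geqslant 30$.

Complex hyperbolic space $\HCn$ has two kinds of reflections. A \textit{complex reflection} is holomorphic and fixes a complex hyperplane. A \textit{real reflection} is an antiholomorphic involution, and fixes a copy of ${\rm H}^n_{\mathbb R}$. Many explicit lattices in ${\rm PU}(n,1)$ are generated by complex reflections, among them the families of \cite{M}, \cite{DM}, \cite{CHL} and \cite{DPP}. Paupert and Will \cite{PW} gave a criterion for writing two elements of ${\rm PU}(2,1)$ in terms of three real reflections. They showed that five Picard modular groups are generated by real reflections up to finite index, and raised the problem of understanding reflectivity for arithmetic complex hyperbolic lattices.

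All these examples have small dimension. The highest dimension in the literature is $13$, reached by a non-cocompact group of Allcock (\cite{A1}, \cite{A2}; see \cite{BM} for a recent account). The cocompact examples which we have found in the literature have dimension at most $4$. This leads to the following question, versions of which appear in \cite{Be} and \cite[Question 3.7]{F}.\\

\textit{Is there a bound on the dimension of complex hyperbolic lattices generated by reflections?}\\

Kapovich conjectured that there is one for complex reflections \cite[Conjecture 10.10(1)]{K2}. We show that there is none, for either kind of reflection, even among cocompact lattices. Let $\zeta=e^{2\pi i/5}$ and $\varphi=(1+\sqrt5)/2$, and let $\Gamma_n$ be the subgroup of ${\rm GL}(n+1,\Z[\zeta])$ preserving the Hermitian form
\begin{equation}\label{form}
-\varphi|z_0|^2+|z_1|^2+\cdots+|z_n|^2 .
\end{equation}
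The Galois conjugate form is positive definite, so the image ${\rm P}\Gamma_n$ of $\Gamma_n$ in ${\rm PU}(n,1)$ is a cocompact lattice \cite{BHC}. We prove the following (Theorems \ref{main}, \ref{complex} and \ref{real}).

\begin{thm*}
Let $n\geqslant 2$.
\begin{enumerate}
\item The cocompact lattice ${\rm P}\Gamma_n$ is generated by complex reflections.
\item The complex reflections of order $10$ in vectors of norm $1$ generate a subgroup of index $2$ in $\Gamma_n$. Any two of their mirrors are orthogonal or disjoint.
\item ${\rm P}\Gamma_n$ has index $2$ in a group generated by real reflections.
\end{enumerate}
\end{thm*}

The group $\Gamma_2$ is classical: it uniformizes the moduli space of binary quintics (\cite{Sh}, \cite{DM}, \cite{GF}). The quadratic form with the same coefficients as \eqref{form} is reflective only for $n\leqslant 7$, by work of Bugaenko \cite{Bu}.

The proof produces no fundamental domain, and goes as follows. Let $L=\Z[\zeta]^{n+1}$ and let $W$ be the group in part 2. Call a \textit{frame} of $L$ a basis in which the form is given by \eqref{form}, taken up to order and roots of unity. We must show that $W$ is transitive on frames. Two frames which differ only in the negative vector and one other vector are $W$-equivalent, because in dimension one we are dealing with a triangle group. We add a second kind of move, which changes two positive vectors and replaces the lattice by a neighbour at the prime above $5$. The argument then has two parts.
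\begin{itemize}
\item To every frame of every lattice reached from $L$ along a \textit{ray} of neighbours we attach a $W$-orbit of frames of $L$, in a way which is invariant under both moves (Theorem \ref{transport}).
\item Any such invariant is constant (Proposition \ref{constant}).
\end{itemize}
The difficulty in the first part is that a reflection of a distant lattice need not preserve $L$. We overcome it using a special feature of $\Gamma_2$: the stabilizers of two orthogonal mirrors generate a group which contains an infinite normal subgroup $N$ of a congruence subgroup (Proposition \ref{fibre}). By strong approximation, the reflections we need can be conjugated by $N$ into reflections of $L$. Since they normalize $N$, conjugation changes them only by an element of $N$, which is already under control.

Geometrically, $N$ comes from the map which forgets one of five points on the projective line. For such maps see \cite{De}, and for the resulting normal subgroups see \cite{K1}. Neighbouring lattices were introduced by Kneser \cite{Kn}. We prove what we need about both. Apart from basic hyperbolic geometry and the algebra of quadratic forms, the proof of transitivity uses only the strong approximation theorem for quadrics. All computations can be done by hand.

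Section 2 describes the geometry in dimensions one and two, and section 3 deals with neighbours and rays. In section 4 we prove that $W$ is transitive on frames. The statements about generation are deduced in section 5.

\section{Geometric preliminaries}

\subsection{Complex hyperbolic space and reflections}
We refer to \cite{G} for background. Hermitian forms are linear in the first variable, and the \textit{norm} of $y$ is $\la y,y\ra$. Given a form of signature $(n,1)$, the space $\HCn$ is the set of lines spanned by vectors of negative norm. A \textit{unit vector} $u$ is a vector of norm $1$, and its \textit{mirror} is the image of $u^\perp$ in $\HCn$. The distance $d$ from a point $[y]$ to the mirror of $u$, and the distance $d'$ between disjoint mirrors of $u$ and $v$, are given by
\begin{equation}\label{dist}
\sinh^2\frac d2=\frac{|\la y,u\ra|^2}{|\la y,y\ra|},\qquad \cosh\frac{d'}2=|\la u,v\ra| .
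\end{equation}

Throughout the paper we put
$$\OO=\Z[\zeta],\qquad \omega=-\zeta^2=e^{-i\pi/5},\qquad \theta=\zeta-\zeta^{-1},\qquad \p=\theta\OO .$$
Then $\omega+\omega^{-1}=\varphi$, $\omega^2=\zeta^{-1}$ and $|\theta|^2=1+\varphi^2=\sqrt5\,\varphi$. The roots of unity in $\OO$ are the ten powers of $\omega$. In $\OO/\p=\F_5$ we have $\zeta=1$, $\omega=-1$ and $\varphi=3$. To a unit vector $u$ we attach the complex reflections
$$S_u(y)=y+(\omega-1)\la y,u\ra u,\qquad s_u(y)=y+(\zeta-1)\la y,u\ra u .$$
They have orders $10$ and $5$, and $s_u=S_u^{-2}$.

\subsection{Lattices, frames and flats}
From now on a lattice is a Hermitian $\OO$-lattice, and ${\rm U}(M)$ is the automorphism group of the lattice $M$.

\begin{dfn}
\begin{itemize}
\item A lattice $M$ is \emph{standard of dimension $m\geqslant1$} if it has an orthogonal basis $(x;e_1,\dots,e_m)$ with $\la x,x\ra=-\varphi$ and $\la e_i,e_i\ra=1$. A \emph{frame} is such a basis, up to permuting the $e_i$ and multiplying the vectors by roots of unity.
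\item A \emph{flat} of $M$ is a standard sublattice $X$ such that $M=X\oplus Y$ orthogonally, where the \emph{complement} $Y$ has an orthonormal basis. Flats of dimension $1$ and $2$ are called \emph{lines} and \emph{planes}.
\end{itemize}
\end{dfn}

We write coordinates as $(y_0;y_1,\dots,y_m)$. If $u,v$ are non-proportional unit vectors of a standard lattice, then $|\la u,v\ra|^2\in\Z[\varphi]$ has its Galois conjugate in $[0,1)$, because the conjugate form is definite. Hence
\begin{equation}\label{orth}
\la u,v\ra=0\quad\mbox{or}\quad|\la u,v\ra|>1 .
\end{equation}
In particular the orthonormal basis of the complement of a flat is unique up to order and roots of unity. We may therefore view frames of $X$ as frames of $M$. Two frames of $M$ are \textit{linked} if they are joined by a chain of frames in which consecutive terms are frames of a common line. Automorphisms of a flat are extended to $M$ by the identity on the complement. In a formula involving automorphisms of a flat, $\zeta$ stands for the scalar on that flat.

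We let $\G(M)$ be the graph whose vertices are the unit vectors of $M$ up to roots of unity, two of them being adjacent when they are orthogonal. The reduction $\overline M=M/\p M$ is a non-degenerate quadratic space over $\F_5$, with form $2y_0^2+y_1^2+\cdots+y_m^2$. The reflections $s_u$ act trivially on it. The \textit{class} of a unit vector is the one-dimensional subspace which it spans in $\overline M$.

\subsection{Lines}
Let $\ell$ be standard of dimension $1$. The space $\overline\ell$ is anisotropic, and there are three classes, spanned by $(0;1)$ and $(1;\pm2)$. Mirrors are points of the disc ${\rm H}^1_\C$.

\begin{lem}\label{line}
The mirrors of the unit vectors of $\ell$ are the vertices of a tessellation by equilateral triangles with angles $\pi/5$. Two vertices $u,v$ are joined by a side if and only if $|\la u,v\ra|=\varphi$, and the three classes give the $3$-colouring of the vertices. Moreover:
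\begin{enumerate}
\item The group generated by the $S_u$ is transitive on vertices. In particular each unit vector belongs to a frame, and this group is transitive on frames.
\item If $|\la u,v\ra|=\varphi$, then $\la s_u,s_v\ra$ acts as the group of all colour-preserving and orientation-preserving symmetries. It is transitive on each class.
\item Every point of the disc is at a distance $d$ from some vertex with $\sinh(d/2)<1$.
\end{enumerate}
\end{lem}

\begin{proof}
The unit vectors $(0;1)$, $(1;\varphi)$, $(1;\varphi\omega)$ have pairwise products of modulus $\varphi$, so they form an equilateral triangle. The rotation $S_{(0;1)}$ has angle $\pi/5$ and sends the second vertex to the third, so the triangle has angles $\pi/5$ and tiles the disc. The rotations $S_u$ at its vertices generate the $(2,3,10)$ triangle group of orientation-preserving symmetries. The rotations $s_u,s_v$ at two of its vertices generate the colour-preserving $(5,5,5)$ subgroup. The circumradius $r$ satisfies $\cosh r=\cot(\pi/3)\cot(\pi/10)<3$, which gives 3.

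It remains to exclude other unit vectors. Let $u,v$ be non-proportional unit vectors, $c=|\la u,v\ra|^2>1$, and $c'\in(0,1)$ its conjugate. The integers $cc'$ and $(c-1)(1-c')$ are at least $1$, whence $(c-1)^2\geqslant c$ and $c\geqslant\varphi^2>2$. By 3 and \eqref{dist}, every mirror is thus a vertex. Finally, the ends of a side have product $\pm2$ modulo $\p$, so their classes differ.
\end{proof}

\subsection{Planes}
Let $\Pi$ be standard of dimension $2$. Up to sign, the vectors of norm $1$ in $\overline\Pi$ are
\begin{equation}\label{ten}
(0;1,0),\quad(0;0,1),\quad(1;\pm2,0),\quad(1;0,\pm2),\quad(2;\pm2,\pm2).
\end{equation}
Their orthogonality graph is the Petersen graph, and $\G(\Pi)$ maps to it.

\begin{lem}\label{plane}
The graph $\G(\Pi)$ is connected, each unit vector belongs to a frame, and the edges of $\G(\Pi)$ correspond to the frames of $\Pi$. All frames of $\Pi$ are linked.
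\end{lem}

\begin{proof}
If $u$ belongs to a frame, then by Lemma \ref{line} every vertex adjacent to $u$ belongs to a frame together with $u$. Let $u'$ be a unit vector with $|\la u',u\ra|>1$. Its projection to $u^\perp$ has norm $1-|\la u',u\ra|^2<0$. By Lemma \ref{line}(3) and \eqref{dist}, some $v$ adjacent to $u$ satisfies $|\la u',v\ra|^2<|\la u',u\ra|^2-1$. Iterating, we reach a vertex equal or adjacent to $u'$. The lemma follows, as two edges with a common vertex $u$ are frames of the line $u^\perp$.
\end{proof}

For a unit vector $u$, let $G_u$ be the group of automorphisms of $\Pi$ which preserve $\OO u$ and act trivially on $\overline\Pi$. By Lemma \ref{line}(2),
\begin{equation}\label{Gu}
G_u=\la s_a,s_b,s_u,\zeta\ra\quad\mbox{ whenever }a,b\perp u\mbox{ and }|\la a,b\ra|=\varphi,
\end{equation}
and $G_u$ is transitive on each of the three classes of vertices adjacent to $u$. Let $R(\Pi)$ be the group generated by all the $G_u$. It is normal in ${\rm U}(\Pi)$. A \textit{corner} is a path $a,b,c$ in $\G(\Pi)$ such that $a$ and $c$ have distinct classes.

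\begin{lem}\label{corner}
\begin{enumerate}
\item If $a,b,c$ is a corner, then $G_a$, $G_b$ and $G_c$ generate $R(\Pi)$.
\item The quotient of $\G(\Pi)$ by $R(\Pi)$ is the Petersen graph.
\item A connected induced subgraph of the Petersen graph with at least three vertices has connected preimage in $\G(\Pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a corner, after moving $a$ by $G_b$ we may assume $|\la a,c\ra|=\varphi$. In suitable coordinates the corner then lies on the two pentagons
\begin{equation}\label{pent}
a=(0;1,0),\ \ b=(0;0,1),\ \ c=(1;\varphi,0),\ \ d^\pm=(\varphi;\varphi,\pm\varphi),\ \ e^\pm=(1;0,\pm\varphi).
\end{equation}
Let $Z$ be a subgroup of $R(\Pi)$, and call $u$ good if $G_u\subset Z$. Goodness is $Z$-invariant. If $a,b,c$ are good, so are $d^\pm$, since $G_{d^\pm}=\la s_c,s_{e^\pm},s_{d^\pm},\zeta\ra$. The vertices $b,d^+,d^-$ represent the three classes adjacent to $c$, so all vertices adjacent to $c$ are good. Each of them is again the end of a good corner, and 1 follows by connectedness.

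The quotient in 2 is a connected covering of the Petersen graph. By \eqref{pent}, every lift of a $5$-cycle to this covering is closed. Filling in the $5$-cycles makes the Petersen graph simply connected, so the covering is trivial.

For 3, a component of the preimage contains a corner and is preserved by $G_u$ for each of its vertices $u$. So it is preserved by $R(\Pi)$, and we conclude by 2.
\end{proof}

\subsection{A normal subgroup}
Fix coordinates on $\Pi$, with basis $(x;e_1,e_2)$. For $j\in\Z$ consider the unit vectors and reflections
\begin{equation}\label{ring}
\begin{gathered}
u_j=\varphi\,(1;\omega^j,\omega^{-j}),\qquad p_j=(1;\varphi\omega^j,0),\qquad q_j=(1;0,\varphi\omega^{-j}),\\
A_j=s_{p_j},\qquad B_j=s_{q_j}.
\end{gathered}
\end{equation}
The vector $u_j$ is orthogonal to $u_{j\pm1}$, $p_j$ and $q_j$. Furthermore
\begin{equation}\label{lantern}
A_ju_{j-1}=\zeta^{-1}u_{j+1},\qquad B_ju_{j+1}=\zeta^{-1}u_{j-1},\qquad A_jB_j=\zeta^{-1}s_{u_j}s_{u_{j+1}}^{-1}.
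\end{equation}
Indeed $\varphi(\omega^{-1}-1)=-\omega^2$, so that $A_0u_{-1}=u_{-1}+\varphi(\omega^2-1)p_0=\omega^2u_1$. The first two relations follow by applying ${\rm diag}(1,\omega,\omega^{-1})$ and exchanging $e_1$ with $e_2$. Then $A_jB_j$ fixes $u_j$, multiplies $u_{j+1}$ by $\zeta^{-2}$ and has determinant $\zeta^2$, which is the third relation.

Call the four classes $(1;\pm2,0)$, $(1;0,\pm2)$ \textit{horizontal} and the other six \textit{vertical}. The vertical classes form three disjoint edges of the Petersen graph, and each horizontal class is adjacent to one end of each of these edges. Hence any frame with two vertical unit vectors defines the same horizontal classes. Let $N$ be the group generated by $\zeta$ and the $s_p$ with $p$ horizontal.

\begin{prop}\label{fibre}
If $a,b$ are orthogonal vertical unit vectors, then $N\subset\la G_a,G_b\ra$.
\end{prop}

\begin{proof}
We may take $(a,b)=(e_1,e_2)$. The group $N_0=\la\zeta,A_0,A_1,B_0,B_1\ra$ is contained in $\la G_{e_1},G_{e_2}\ra$. The pairs
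$$(q_0,q_1),\quad(p_0,p_1),\quad(p_0,q_0),\quad(p_1,q_1)$$
have products of modulus $\varphi$, and are orthogonal to $e_1$, $e_2$, $u_0$, $u_1$ respectively. By Lemma \ref{line}(2), $N_0$ has two descriptions. It is generated by $\zeta$ and all $s_p$ with $p$ horizontal and orthogonal to $e_1$ or $e_2$. It is also generated by $\zeta$ and all $s_p$ with $p$ horizontal and orthogonal to $u_0$ or $u_1$. Consequently $N_0$ is normalized by $s_{e_1}$, $s_{e_2}$ and $s_{u_0}$.

By \eqref{Gu}, the normalizer contains $G_{e_1}$, $G_{e_2}$ and $G_{p_0}=\la s_{e_2},s_{u_0},s_{p_0},\zeta\ra$. It therefore contains $R(\Pi)$, by Lemma \ref{corner}(1). Since $p_0,p_1,q_0,q_1$ represent the four horizontal classes, Lemma \ref{corner}(2) gives $N_0=N$.
\end{proof}

\subsection{Normal forms modulo $\p$}
\begin{lem}\label{witt}
Let $X$ be standard of dimension $m\geqslant2$, let $\Phi$ be a frame and $y\in\overline X$ a non-zero vector. Any non-zero element of $\F_5^{m+1}$ with the same norm as $y$ is the coordinate vector of $y$ in a basis representing a frame linked to $\Phi$.
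\end{lem}

\begin{proof}
If $m=2$, every orthogonal basis of $\overline X$ with norms $(2;1,1)$ lifts to a frame by Lemma \ref{corner}(2). The statement follows from Witt's theorem and Lemma \ref{plane}.

For larger $m$, we can thus replace $(y_0;y_i,y_j)$, if it is non-zero, by any non-zero triple of the same norm. It suffices to show that such operations reduce to at most two the number of non-zero $y_i$ with $i\geqslant1$. A non-isotropic triple can be replaced by one ending in $0$. If $y_1y_2y_3\neq0$ and $(y_0;y_1,y_2)$ is isotropic, replace it by $(0;1,2)$. Then one of $(0;1,y_3)$ and $(0;2,y_3)$ is non-isotropic.
\end{proof}

\section{Neighbouring lattices and rays}

\subsection{Neighbours}
Let $M$ be standard of dimension at least $2$, and let $\xi\in M$ reduce to a non-zero isotropic vector of $\overline M$. The norm of $\xi$ is real, so it lies in $\p^2$. Put
$$M_\xi=\{y\in M:\la y,\xi\ra\in\p\},\qquad M(\xi)=M_\xi+\OO\,\theta^{-1}\xi .$$
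The lattice $M'=M(\xi)$ is integral, and $M\cap M'=M_\xi$ has index $5$ in both $M$ and $M'$. So $M'$ is unimodular. We call it a \textit{neighbour} of $M$, and call $\F_5\xi\subset\overline M$ the \textit{direction} of $M'$ at $M$. The relation is symmetric: if $\eta\in M\setminus M'$, then $M=M'(\theta\eta)$.

A frame is \textit{adapted} to a direction if that direction lies in the span of two of its unit vectors. By Lemma \ref{witt}, every frame is linked to an adapted one.

\begin{lem}\label{companion}
Let $\Phi=(x;e_1,\dots,e_m)$ be a frame of $M$, and suppose that the direction of a neighbour $M'$ lies in the span of $e_1,e_2$. Then $M'$ has a unique frame of the form $\Phi'=(x;e_1',e_2',e_3,\dots,e_m)$. In particular every neighbour of $M$ is standard.
\end{lem}

\begin{proof}
We may assume $\xi\equiv e_1+2e_2$. The vectors $x,e_3,\dots,e_m$ lie in $M_\xi$ and span an orthogonal summand of $M'$. The other summand is unimodular, and contains $D=M_\xi\cap(\OO e_1+\OO e_2)$ with index $5$. As $D^*/D$ has order $25$, there are at most six unimodular lattices between $D$ and its dual $D^*$. One is $\OO e_1+\OO e_2$. Five others have the orthonormal bases
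$$\theta^{-1}(e_1-\varphi\zeta^ie_2),\quad\theta^{-1}(\varphi e_1+\zeta^ie_2)\qquad(0\leqslant i\leqslant4).$$
They are distinct, because $1+\varphi^2\zeta^i\notin\p^2$ when $\zeta^i\neq1$.
\end{proof}

We call $\Phi$ and $\Phi'$ \textit{companions}. The frame $\Phi'$ is adapted to the direction of $M$ at $M'$.

\subsection{Rays}
\begin{dfn}
A \emph{ray} of length $t\geqslant0$ is a sequence $(M_0,\dots,M_t)$ of standard lattices, each a neighbour of the next, such that for $0<i<t$ the directions of $M_{i-1}$ and $M_{i+1}$ at $M_i$ are not orthogonal. If $t\geqslant 1$, its \emph{backward direction} is the direction of $M_{t-1}$ at $M_t$.
\end{dfn}

The useful property of rays is that a single congruence brings a vector of $M_t$ back to $M_0$.

\begin{lem}\label{onecong}
Let $(M_0,\dots,M_t)$ be a ray with $t\geqslant1$. There is $y\in M_t$ spanning the backward direction such that every $e\in M_t$ with $\la e,y\ra\in\p^t$ belongs to all the $M_i$.
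\end{lem}

\begin{proof}
Choose $\eta\in M_0\setminus M_1$ and write $M_{i+1}=M_i(\xi_i)$. If $\theta^i\eta\in M_i\setminus M_{i+1}$, then $\theta^{i+1}\eta$ spans the direction of $M_i$ at $M_{i+1}$. When $i+1<t$ it is therefore not in $M_{i+2}$. By induction, $\theta^i\eta\in M_i$ and $\la\xi_i,\theta^i\eta\ra\notin\p$ for all $i<t$, and $y=\theta^t\eta$ spans the backward direction.

The hypothesis on $e$ says that $\la e,\eta\ra\in\OO$. If $e\in M_{i+1}$, write $e=e_0+c\,\theta^{-1}\xi_i$ with $e_0\in M_i$ and $c\in\OO$. Pairing with $\theta^i\eta$ gives $c\in\p$, so $e\in M_i$.
\end{proof}

Let $f\in M[1/5]$ be a unit vector, and write $f=\theta^{-s}\xi$ with $\xi\in M\setminus\p M$ and $s\geqslant0$. Define
\begin{equation}\label{rayf}
M^0=M,\qquad M^{i+1}=M^i(\theta^{-i}\xi)\quad(0\leqslant i<s).
\end{equation}
The vector $\theta^{-i-1}\xi$ lies in $M^{i+1}\setminus M^i$. Its reduction at $M^{i+1}$ is thus non-zero and not orthogonal to the direction of $M^i$. Hence \eqref{rayf} is a well-defined ray, and $f\in M^s$. We call it the \textit{ray towards} $f$. If $f\in X[1/5]$ for a flat $X$ of dimension at least $2$ with complement $Y$, then $M^i=X^i\oplus Y$, where $(X^i)$ is the ray from $X$ towards $f$.

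\subsection{Approximation}
We use the following form of strong approximation. It is \cite[104:3]{OM} combined with the Hasse--Minkowski theorem.

\begin{thm}\label{SA}
Let $\Lambda$ be a non-degenerate quadratic $\Z[\varphi]$-lattice of rank at least $4$, isotropic at a place $v_0$ of $\Q(\sqrt5)$. Suppose that $1$ is represented at both real places, and by $\Lambda_\q$ for every prime $\q\neq v_0$. Then the rational vectors of norm $1$ which are integral at all primes $\q\ne v_0$ are dense in
$\prod_{\q\neq v_0}\{y\in\Lambda_\q:\ y\mbox{ has norm }1\}$.
\end{thm}

We apply it to Hermitian lattices of rank $2$, viewed as quadratic lattices of rank $4$.

\begin{lem}\label{approx}
Let $\ell$ be standard of dimension $1$, let $y\in\ell\setminus\p\ell$, and let $e\in\ell$ be a unit vector with $\la e,y\ra\in\p$. For every $t$ there is a unit vector $e'\in\ell$ in the class of $e$ with $\la e',y\ra\in\p^t$.
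\end{lem}

\begin{proof}
The norm of $y$ is a $\p$-adic unit, as $\overline\ell$ is anisotropic. So the projection of $e$ to $y^\perp$ is congruent to $e$ modulo $\p$. Its norm is $1$ modulo $\sqrt5$, hence a local square. After rescaling we get a $\p$-adic unit vector which is congruent to $e$ and orthogonal to $y$. Approximate it using Theorem \ref{SA}, with $v_0$ the indefinite real place.
\end{proof}

\begin{lem}\label{aux}
Let $(x;e_1,\dots,e_m)$ be a frame of $X$ with $m\geqslant3$, let $\Pi$ be the plane spanned by $x,e_1,e_2$, and let $u\in X$ be a unit vector congruent to $x+2e_3$. Then $\Pi[1/5]$ contains a unit vector $f$ orthogonal to $u$. If $f=\theta^{-s}\xi$ as above, the reduction of $\xi$ lies in the span of $e_1,e_2$.
\end{lem}

\begin{proof}
The lattice $\Lambda=\Pi\cap u^\perp$ has rank $2$, and its reduction is the span of $e_1,e_2$. This is a hyperbolic plane, so $\Lambda$ is non-degenerate, and isotropic at $v_0=(\sqrt5)$. It has positive vectors at both real places.

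Any other prime $\q$ is unramified in $\OO$. As $\Lambda$ is a primitive sublattice of rank $2$ in a unimodular lattice of rank $3$, its Hermitian form is non-zero modulo $\q$. The local trace is onto, so $\Lambda_\q$ represents a unit. The local norm is onto on units, so $\Lambda_\q$ represents $1$. Now apply Theorem \ref{SA}.
\end{proof}

\begin{cor}\label{inframe}
Every unit vector $u$ of a standard lattice $X$ belongs to a frame. Consequently, the orthogonal complement of an orthonormal family of fewer than $\dim X$ vectors is a flat.
\end{cor}

\begin{proof}
We use induction on $m=\dim X$, the cases $m\leqslant2$ being known. By Lemma \ref{witt} we may assume that we are in the situation of Lemma \ref{aux}. Let $(X^i)$ be the ray towards $f$; all its terms contain $u$. Since $f$ lies in the plane $\Pi^s$, it belongs to a frame of $X^s$. By induction applied to $X^s\cap f^\perp$, so does $u$. Thus $X^s\cap u^\perp$ is standard. The lattices $X^i\cap u^\perp$ are successive neighbours, so all are standard by Lemma \ref{companion}.
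\end{proof}

\section{Frames, labels and complex reflections}

\subsection{Main results}
All lattices in rays are now standard lattices of dimension $n\geqslant2$ in a fixed Hermitian space $V$ over $\Q(\zeta)$. For such a lattice $L$, let $W(L)$ be the group generated by the $S_u$, for all unit vectors $u\in L$. Let $Q(L)$ be the set of $W(L)$-orbits of frames of $L$.

\begin{thm}\label{main}
The group $W(L)$ is transitive on the frames of $L$. In particular it has finite index in ${\rm U}(L)$.
\end{thm}

We deduce this from the next statement, whose proof occupies the rest of the section.

\begin{thm}\label{transport}
One can attach to each ray $\rho=(M_0,\dots,M_t)$ a map $F_\rho$ from the frames of $M_t$ to $Q(M_0)$, with the following properties.
\begin{itemize}
\item[(a)] If $t=0$, then $F_\rho$ sends a frame to its orbit.
\item[(b)] $F_\rho$ takes the same value on linked frames.
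\item[(c)] If $t\geqslant1$ and $\rho'=(M_0,\dots,M_{t-1})$, then $F_\rho$ and $F_{\rho'}$ agree on companions.
\item[(d)] $F_{g\rho}(g\Phi)=gF_\rho(\Phi)$ for every isometry $g$ of $V$.
\end{itemize}
\end{thm}

For a flat $X$ of $M$ and $w\in\overline M$, we write $w_X$ for the projection of $w$ to $\overline X$.

\begin{prop}\label{constant}
Let $\rho$ be a ray of positive length ending at $M$, with backward direction $\F_5w$. Let $X$ be a flat of $M$ of dimension $m\geqslant2$ with $w_X\neq0$. Then $F_\rho$ is constant on the frames of $X$.
\end{prop}

\begin{proof}
We use induction on $m$, for all rays at once. The case $m=2$ follows from (b) and Lemma \ref{plane}. Let $m\geqslant3$ and let $\Phi,\Psi$ be frames of $X$. The five triples
$$(a;b,c)=(1;2,2),\ (1;2,0),\ (2;2,0),\ (1;1,0),\ (2;1,0)$$
have norms $0,1,2,3,4$, and all satisfy $ab(b^2+c^2)\neq0$. By Lemma \ref{witt} and (b), we may assume that $\Phi=(x;e_1,\dots,e_m)$ and $w_X=ax+be_1+ce_2$ for one of these triples. For the same reason we may assume that $\Psi$ contains a unit vector $u\equiv x+2e_3$.

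Take $\Pi$ and $f=\theta^{-s}\xi$ as in Lemma \ref{aux}, and let $(M^i)$ be the ray towards $f$. If $s\geqslant1$, then $\xi$ reduces to a multiple of $e_1\pm2e_2$. This is not orthogonal to $w$, because $(b+2c)(b-2c)=b^2+c^2$. Therefore $\rho$ followed by $M^1,\dots,M^i$ is a ray $\rho_i$, with $\rho_0=\rho$.

Let $Z$ be either of the flats $\Pi$ and $X\cap u^\perp$. In both cases $f\in Z[1/5]$ and $2\leqslant\dim Z<m$. The backward direction of $\rho_i$ has non-zero projection to $Z^i$. For $i\geqslant1$ it lies in the reduction of $Z^i$, and for $i=0$ we use $b\neq0$. By induction, $F_{\rho_i}$ is constant on the frames of $Z^i$. For $i<s$, some frame of $Z^i$ has a companion in $Z^{i+1}$, so by (c) this constant does not depend on $i$. By Corollary \ref{inframe}, $Z^s$ has a frame containing $f$.

It follows that $F_\rho(\Phi)$ and $F_\rho(\Psi)$ are both values of $F_{\rho_s}$ on frames of the flat $X^s\cap f^\perp$, which has dimension $m-1$. The backward direction of $\rho_s$ has non-zero projection to this flat. Indeed, if $s\geqslant1$ it is isotropic and lies in the reduction of $X^s$, so it is not spanned by $f$. If $s=0$ we use $a\neq0$. By induction, $F_\rho(\Phi)=F_\rho(\Psi)$.
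\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be a neighbour of $L$. By Proposition \ref{constant}, $F_{(L,M)}$ is constant. Every frame of $L$ is linked to one which has a companion in $M$. Hence $F_{(L)}$ is constant, which means that $Q(L)$ is a point. The index is finite because frames have finite stabilizers.
\end{proof}

\subsection{Labels}
We construct the maps $F_\rho$ by induction on $t$. For $t=0$, property (b) follows from Lemma \ref{line}(1). For $t\geqslant1$, properties (b) and (c) determine $F_\rho$, since every frame is linked to an adapted one. So (d) will be automatic, and only existence is at issue.

Fix $t\geqslant1$, a lattice $M$, and a non-zero isotropic vector $w\in\overline M$. Let $U_w$ be the stabilizer of $w$ in ${\rm U}(M)$. We treat simultaneously all rays of length $t$ which end at $M$ with backward direction $\F_5w$.

\begin{dfn}
A \emph{label} is a function $\lambda$ assigning to each such ray $\rho=(M_0,\dots,M_t)$ an element of $Q(M_0)$. The group $U_w$ acts on labels by $(g\lambda)(\rho)=g\,\lambda(g^{-1}\rho)$.
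\end{dfn}

Property (c) prescribes a label for each frame adapted to $\F_5w$. This assignment is $U_w$-equivariant, by (d) for rays of length $t-1$. We have to extend it to a labelling of all frames of $M$ which is constant on every line.

The \textit{sign} of a unit vector is $\sgn(u)=\la u,w\ra^2\in\{0,1,-1\}\subset\F_5$, and $u$ is \textit{null} if its sign is $0$. All the $s_u$ belong to $U_w$, and so does $S_u$ when $u$ is null. The \textit{support} of a frame is its number of non-null unit vectors. The \textit{weight} of a flat is its dimension plus the number of non-null basis vectors of its complement. It bounds the support of the frames of the flat.

\begin{prop}\label{extend}
Let $k\geqslant2$. Suppose given a $U_w$-equivariant labelling of the frames of support at most $k$, which is constant on each line of weight at most $k$. If $k=2$, suppose also that it is constant on each line $\ell$ of weight $3$ with $w_\ell=0$. Then it extends to a $U_w$-equivariant labelling of the frames of support at most $k+1$, which is constant on each line of weight at most $k+1$.
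\end{prop}

\begin{proof}[Proof of Theorem \ref{transport}, assuming Proposition \ref{extend}]
Lines have anisotropic reduction, so every frame has support at least $2$ and every line has weight at least $2$. A frame of support $2$, or a line of weight $2$, lies in a unique plane $\Pi$ of weight $2$, and $w\in\overline\Pi$. This plane has adapted frames. For any of our rays, their companions are frames of a single plane of $M_{t-1}$, hence are linked. So the adapted frames of $\Pi$ have a common label, which we give to all frames of $\Pi$.

If $\ell$ has weight $3$ and $w_\ell=0$, then all its frames are adapted, and their companions are frames of the line $\ell$ of $M_{t-1}$. So they have a common label. We now apply Proposition \ref{extend} for $k=2,\dots,n-1$. Evaluating the resulting labels at $\rho$ defines $F_\rho$.
\end{proof}

The following lemma is the only place in the inductive step where the definition of $W$ is used.

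\begin{lem}\label{key}
Let $\lambda$ be a label and $\E$ a set of null unit vectors of $M$. Suppose that
\begin{itemize}
\item[(i)] $S_e\lambda$ does not depend on $e\in\E$;
\item[(ii)] for every $y\in M$ reducing to $w$, some $e\in\E$ satisfies $\la e,y\ra\in\p^t$.
\end{itemize}
Then $S_e\lambda=\lambda$ for all $e\in\E$. Condition (ii) holds if $\E$ is non-empty and consists of all null unit vectors of a line $\ell$ with $w_\ell\neq0$.
\end{lem}

\begin{proof}
Let $\rho=(M_0,\dots,M_t)$ be one of our rays. By (ii) and Lemma \ref{onecong}, some $e\in\E$ lies in all the $M_i$. Then $S_e$ fixes $\rho$ and belongs to $W(M_0)$, so $(S_e\lambda)(\rho)=\lambda(\rho)$. By (i), this equality holds for every $e\in\E$. The last assertion is Lemma \ref{approx}, applied to the projection of $y$ to $\ell$.
\end{proof}

We will always check (i) in the same way. If $e'=ge$ with $g$ in a group normalized by $S_e$, then $S_e^{-1}S_{e'}=(S_e^{-1}gS_e)g^{-1}$ belongs to that group.

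\subsection{The three types of planes}
For a flat $X$ put $\nu(X)=\la w_X,w_X\ra\in\F_5$. Then $\nu(X\cap u^\perp)=\nu(X)-\sgn(u)$ for a unit vector $u\in X$. As $\nu(M)=0$, the signs in the complement of $X$ add up to $-\nu(X)$. From now on $\eps$ denotes $\pm1$. The signs of the three classes of a line are as follows:
\begin{equation}\label{linesigns}
\begin{array}{c|ccc}
\nu(\ell)&0&\eps&2\eps\\ \hline
\mbox{signs}&(0,0,0)&(\eps,-\eps,-\eps)&(0,-\eps,-\eps)
\end{array}
\end{equation}
If $\Pi$ is a plane with $w_\Pi\neq0$, then in suitable coordinates $w_\Pi$ is a multiple of $(1;0,0)$, $(0;1,0)$ or $(0;1,2)$. The signs are read off from \eqref{ten}.
\begin{itemize}
\item \textit{Type I}: $\nu(\Pi)=2\eps$. The ends of one vertical edge are null, those of the other two vertical edges have sign $\eps$, and the horizontal classes have sign $-\eps$.
\item \textit{Type II}: $\nu(\Pi)=\eps$. One class has sign $\eps$ and the three adjacent classes are null. The other six have sign $-\eps$ and form a hexagon.
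\item \textit{Type III}: $\nu(\Pi)=0$. No class is null, and the classes of each sign form a pentagon.
\end{itemize}

\begin{lem}\label{typeI}
Let $\Pi$ be a plane of type I and $a,b\in\Pi$ orthogonal vertical unit vectors. A label fixed by $G_a$ and $G_b$ is fixed by $R(\Pi)$, and by $S_e$ for every null $e\in\Pi$.
\end{lem}

\begin{proof}
By Proposition \ref{fibre}, such a label $\lambda$ is fixed by $N$. Let $e\in\Pi$ be null, and choose a null vertex $v$ adjacent to it. The group $N\cap G_v$ is transitive on the null vertices of the line $\Pi\cap v^\perp$, and $S_e$ normalizes $N$. By Lemma \ref{key}, $S_e$ fixes $\lambda$. Hence so does $G_e$, by \eqref{Gu}. This applies to every null $e$.

Let $p$ be horizontal and adjacent to $e$. In the line $\Pi\cap p^\perp$, the orientation-preserving symmetries which preserve the null colour form a $(2,5,10)$ triangle group. This group is generated by the conjugates of its generator of order $10$, that is by the $S_{e'}$ with $e'$ null. Thus for each unit vector $u$ of this line, $\lambda$ is fixed by an element which fixes $p$ and acts on the line as $c\,s_u$, with $c$ a root of unity. Its sixth power is $s_u$ times a power of $\zeta s_p^{-1}\in N$. So $s_u$ fixes $\lambda$, and therefore $G_p$ does. Now apply Lemma \ref{corner}(1) to the corner $p,e,v$.
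\end{proof}

We now assume the hypotheses of Proposition \ref{extend}. A frame is \textit{low} if its support is at most $k$, and \textit{high} if its support is $k+1$.

\begin{lem}\label{low}
The low frames of a plane $\Pi$ of weight $k+1$ and of type I or II have a common label. So do the low frames of a line of weight $k+1$ with $\nu\in\{0,\pm2\}$.
\end{lem}

\begin{proof}
The low frames of $\Pi$ are the edges with a null vertex. For $e$ null, the line $\Pi\cap e^\perp$ has weight $k$. Its frames have a common label $\lambda_e$, which is fixed by $G_e$.

In type I, if $e,e'$ are adjacent null vertices, then $\lambda_e=\lambda_{e'}$ is fixed by $R(\Pi)$ by Lemma \ref{typeI}. We conclude by Lemma \ref{corner}(2).

Let $\Pi$ be of type II, with $\nu(\Pi)=\eps$. We distinguish two cases.
\begin{enumerate}
\item Suppose that the complement of $\Pi$ has a unit vector $v$ of sign $\eps$. If $u\in\Pi$ has sign $-\eps$, then $(\Pi\cap u^\perp)\oplus\OO v$ is a plane of type I and weight $k+1$. So the low frames of $\Pi\cap u^\perp$ have a common label. Each null $e$ is the middle of a corner whose ends have sign $-\eps$, hence $\lambda_e$ is fixed by $R(\Pi)$. In particular it depends only on the class of $e$.

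Any null $e'$ lies in a line $\Pi\cap u^\perp$ as above, and $G_u$ is transitive on the null vertices of that line. Since $R(\Pi)$ is normal in ${\rm U}(\Pi)$, Lemma \ref{key} shows that $S_{e'}$ fixes every $\lambda_e$. But $S_{e'}$ exchanges the two null classes other than that of $e'$. Thus all the $\lambda_e$ coincide.

\item Otherwise the $k-1$ non-null basis vectors of the complement all have sign $-\eps$. Take $h\in\Pi$ of sign $\eps$ and put $\ell=\Pi\cap h^\perp$, so that $w_\ell=0$. The frames of $\ell$ have a common label $\lambda$. For $k=2$ this is a hypothesis. For $k>2$, adding to $\ell$ a vector of sign $-\eps$ from the complement gives a plane covered by case 1. Two vertices of $\ell$ of distinct classes form a corner with $h$, so $R(\Pi)$ fixes $\lambda$. As $\ell$ meets all three null classes, every $\lambda_e$ equals $\lambda$.
\end{enumerate}
Finally, adding a non-null vector of the complement to a line as in the statement gives a plane of type I or II and weight $k+1$.
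\end{proof}

We call these common labels the labels of the planes and lines in question.

\subsection{Labelling the high frames}
For a frame $\Phi=(x;e_1,\dots,e_n)$, let $\nu(\Phi)\in\{0,\pm2\}$ be the norm of the projection of $w$ to $\F_5x$. If $\Phi$ is high, the lines of weight at most $k+1$ through $\Phi$ are the $\OO x+\OO e_i$ with $e_i$ non-null. They have weight $k+1$ and $\nu=\nu(\Phi)+\sgn(e_i)$.

Call a high frame \textit{regular} if $\nu(\Phi)=2\eps$ and some $e_i$ has sign $\eps$. The corresponding line has $\nu=-2\eps$, so it has a label. Two such lines span a plane of type II, so this label does not depend on $i$. We give it to $\Phi$.

Next let $\ell$ be a line of weight $k+1$ with $\nu(\ell)=\eps$. By \eqref{linesigns} all its frames are high, and they have $\nu=0$ or $\nu=2\eps$, both values occurring. Call $\ell$ \textit{regular} if its complement has a unit vector $v$ of sign $\eps$. Its frames with $\nu=2\eps$ are then regular, and they all carry the label of the type I plane $\ell\oplus\OO v$. This label is therefore independent of $v$, and we call it the label of $\ell$.

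Call a frame \textit{balanced} if it is high and $\nu(\Phi)=0$. Suppose that a balanced frame $\Phi$ has at least two vectors of sign $\eps$. The corresponding lines through $\Phi$ are regular, and any two of them have the label of the type I plane which they span. We denote this label by $\lambda^\eps(\Phi)$. All these definitions are $U_w$-equivariant.

\begin{lem}\label{typeIII}
Let $\Pi$ be a plane of type III and weight $k+1$ whose complement has a unit vector of sign $\eps$. Then $\lambda^\eps$ is defined and constant on the balanced frames of $\Pi$.
\end{lem}

\begin{proof}
A balanced frame $\Phi$ of $\Pi$ is an edge with one vertex of each sign. If $u$ is the vertex of sign $-\eps$, then $\lambda^\eps(\Phi)$ is the label of the regular line $\Pi\cap u^\perp$. Two adjacent vertices of sign $-\eps$ give lines which share a regular frame, and so have the same label. These vertices span a connected graph by Lemma \ref{corner}(3).
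\end{proof}

One compatibility remains, and it cannot be seen in any single plane. We prove it in the next subsection.

\begin{prop}\label{twosigns}
If a balanced frame $\Phi$ has at least two vectors of each sign, then $\lambda^+(\Phi)=\lambda^-(\Phi)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{extend}, assuming Proposition \ref{twosigns}]
A balanced frame has $k+1\geqslant3$ non-null vectors, so at least one of $\lambda^\pm(\Phi)$ is defined. We give it this label. The labelling is now constant on regular lines. It is also constant on lines of weight $k+1$ with $\nu\in\{0,\pm2\}$: by \eqref{linesigns}, the high frames of such a line are regular and carry its label.

A high frame $\Phi$ which is still unlabelled has $\nu(\Phi)=2\eps$, and all its non-null vectors have sign $-\eps$. The lines of weight $k+1$ through $\Phi$ have $\nu=\eps$ and are not regular. Any two of them span a plane of type III whose complement has a vector of sign $-\eps$. By Lemma \ref{typeIII}, all balanced frames on these lines have the same label, and we give it to $\Phi$. Every non-regular line of weight $k+1$ with $\nu=\pm1$ consists of balanced frames and of frames of this last kind, and contains both. So the labelling is constant on these lines as well.
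\end{proof}

\subsection{Frames with two vectors of each sign}
Let $\Phi$ be as in Proposition \ref{twosigns}. Let $\Omega$ be the flat spanned by $x$ and by four unit vectors of $\Phi$, two of each sign. It has weight $k+1$. After reordering these vectors and replacing some by their negatives, we have
\begin{equation}\label{wOmega}
w_\Omega=e_1+3e_2+e_3+2e_4,\qquad\nu(\Omega)=0 .
\end{equation}
In this subsection orthogonal complements are taken in $\Omega$ unless otherwise stated. We use Corollary \ref{inframe} freely.

Let $u,v\in\Omega$ be orthogonal unit vectors and $\Pi=\{u,v\}^\perp$. Call the pair \textit{mixed} if $u,v$ have opposite non-zero signs and $w_\Pi\neq0$. In that case Lemma \ref{typeIII} applies to $\Pi$ for both signs, and we let $\lambda(u,v)$ be the value of $\lambda^{\sgn(v)}$ on its balanced frames.

If the pair is not mixed, the low frames of $\Pi$ have a common label, which we denote by $\lambda(u,v)=\lambda(v,u)$. Indeed, if $u,v$ have the same non-zero sign, then $\Pi$ has type I and weight $k+1$. In the remaining cases all lines of $\Pi$ have weight at most $k$.

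\begin{lem}\label{link}
Let $u\in\Omega$ be a unit vector.
\begin{enumerate}
\item The function $\lambda(u,\cdot)$ is constant on each component of $\G(u^\perp)$.
\item If $\sgn(u)=\eps$, there is a function $\mu(u,\cdot)$, constant on each component of $\G(u^\perp)$, such that $\mu(u,v)=\lambda^\eps(\Psi)$ whenever $\Psi$ is a balanced frame of $\Omega$ containing $u$ and $v$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $v,v'$ be adjacent in $\G(u^\perp)$ and put $\ell=\{u,v,v'\}^\perp$. Suppose that neither $(u,v)$ nor $(u,v')$ is mixed. Then one of the three vectors is null, or all three have the same sign and $\nu(\ell)=\pm2$. Either way $\ell$ has a low frame, so $\lambda(u,v)=\lambda(u,v')$.

Suppose now that $(u,v')$ is mixed. Then $v$ is not null and $\nu(\ell)=\pm1$, so $\ell$ has a balanced frame $\Psi$. Both labels equal $\lambda^{\sgn(v')}(\Psi)$. For a mixed pair this is the definition. If $v$ has the sign of $u$, then $\{u,v\}^\perp$ is the type I plane used to define $\lambda^{\sgn(v')}(\Psi)$.

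2. If $(u,v)$ is mixed, $\mu(u,v)$ is given by Lemma \ref{typeIII}. Let $v$ have sign $\eps$, so that $\Pi=\{u,v\}^\perp$ has type I. A balanced frame $\Psi$ of $\Pi$ is a vertical edge $(a,b)$ whose ends have sign $-\eps$. The line $\Pi\cap a^\perp$ lies in the type III plane $\{u,a\}^\perp$. By Lemma \ref{typeIII}, the subgroup $G_a$ of ${\rm U}(\Pi)$ fixes $\lambda^\eps(\Psi)$, and likewise $G_b$ does. By Lemma \ref{typeI}, this label is fixed by $R(\Pi)$ and by $S_e$ for $e\in\Pi$ null. Together these are transitive on the balanced frames of $\Pi$, since $S_e$ exchanges the two non-null vertical edges of the Petersen graph. So $\mu(u,v)$ is well defined here too.

Let $v,v'$ be adjacent vertices of the two kinds just treated. If one of them has sign $-\eps$, then $u,v,v'$ lie in a balanced frame, so $\mu(u,v)=\mu(u,v')$. If both have sign $\eps$, then $\{u,v,v'\}^\perp$ has $\nu=2\eps$. It contains a vertex $v''$ of sign $-\eps$, the pair $(u,v'')$ is mixed, and we pass through $v''$.

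Two kinds of vertices remain, and they lie in no balanced frame of $\Omega$ with $u$. First let $v$ be null, so that $\{u,v\}^\perp$ has type II. Its vertices of sign $\eps$ lie over the hexagon and span a connected graph. Let $\mu(u,v)$ be the value taken on them. No vertex adjacent to $v$ is mixed with $u$. Two adjacent null vertices receive the same value, because by \eqref{linesigns} some vertex of sign $\eps$ is adjacent to both. Finally, let $v$ have sign $-\eps$, with $w$ projecting to zero in $\{u,v\}^\perp$. The vertices adjacent to $v$ are all null and span a connected graph. Let $\mu(u,v)$ be the value taken on them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twosigns}]
We place the configuration \eqref{ring} in a sublattice of $\Omega$ which is not a flat.

\medskip
\noindent\textit{Step 1: the sublattice $P$.} Let $\widehat P$ be an abstract standard lattice of dimension $2$, with the vectors \eqref{ring}. Let $P\supset\p\widehat P$ be the sublattice of index $5$ defined by $y_1\equiv y_2$ modulo $\p$. By \eqref{ten}, its unit vectors are those in the classes of $u_0$ and $u_1$. Since $\la u_{-1},u_1\ra=-\varphi^2$, the vector
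$$z=\varphi^{-1}(u_{-1}+\varphi^2u_1)\in\p\widehat P$$
is orthogonal to $u_0,u_1$ and has norm $-\sqrt5$. Comparing determinants shows that $(z,u_0,u_1)$ is a basis of $P$. We embed $P$ isometrically in $\Omega$ by
$$u_0=e_1,\qquad u_1=e_2,\qquad z=\varphi x+e_3+e_4 .$$
From \eqref{wOmega} and $u_{-1}=\varphi z-\varphi^2u_1$ we get
\begin{equation}\label{values}
\la u_{-1},w\ra=2,\qquad\la u_0,w\ra=1,\qquad\la u_1,w\ra=3,\qquad\la z,w\ra=3 .
\end{equation}

Let $H$ be the stabilizer of $P$ in ${\rm U}(\widehat P)$. It contains $R(\widehat P)$, the $S_u$ with $u\in P$, and the maps ${\rm diag}(1,\omega,\omega^{\pm1})$. In particular it is transitive on the vertices of $\G(P)$.

An element $g\in H$ acts on $P^*/P\cong\OO/\p^2$ by a scalar. This scalar is $\pm1$ modulo $\p$, as $g$ preserves the form, so it is represented by a unique root of unity $c$. Extend $g$ by the scalar $c$ on $P^\perp$. If $y\in\Omega$ has projection $y'\in P^*$, then $gy-cy=gy'-cy'\in P$, so the extension preserves $\Omega$. In this way we regard $H$ as a subgroup of ${\rm U}(\Omega)$. The scalar $\zeta$ becomes the scalar $\zeta$ on $\Omega$, and for $u\in P$ the reflections $S_u,s_u$ become the corresponding reflections of $\Omega$. The elements $A_j,B_j$ need not fix $w$.

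The vector $u_1-u_{-1}$ lies in $\p\widehat P$, and by \eqref{ring} we have $u_{j+1}-u_{j-1}\equiv(-1)^j(u_1-u_{-1})$ modulo $\p^2\widehat P$. The group $R(\widehat P)$ acts trivially on $\p\widehat P/\p^2\widehat P$, and $\p^2\widehat P\subset\p\Omega$. Hence
\begin{equation}\label{step}
\la gu_{j+1},w\ra-\la gu_{j-1},w\ra=(-1)^j\qquad\mbox{for all }g\in R(\widehat P).
\end{equation}

\medskip
\noindent\textit{Step 2: labels of the unit vectors of $P$.} For a unit vector $u\in P$, the unit vectors of $P$ orthogonal to $u$ lie in a single component of $\G(u^\perp)$. It is enough to check this for $u=u_0$, where they form the orbit of $u_1$ under $\la A_0,B_0\ra$. Both $A_0^{-1}$ and $B_0$ send the vertex $u_1$ to $u_{-1}$. So they preserve the component of $u_1$, because
$$u_1=e_2,\quad e_3,\quad x-\varphi e_2,\quad u_{-1}$$
is a path in $\G(u_0^\perp)$.

We may thus write $\lambda(u)=\lambda(u,v)$ and, for $u$ non-null, $\mu(u)=\mu(u,v)$, where $v\in P$ is any unit vector orthogonal to $u$. The function $\lambda$ is equivariant under $H\cap U_w$. Modulo $\p$, the vector $z$ is orthogonal to $P$ but not to $w$. So every orthogonal pair in $P$ with opposite non-zero signs is mixed. For orthogonal unit vectors $u,v\in P$ we obtain three rules:
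\begin{itemize}
\item[(R1)] if $\sgn(u)\sgn(v)\neq-1$, then $\lambda(u)=\lambda(v)$;
\item[(R2)] if $\sgn(u)\sgn(v)=-1$, then $\mu(u)=\lambda(v)$;
\item[(R3)] if $\sgn(u)\sgn(v)=1$, then $\mu(u)=\mu(v)$.
\end{itemize}
Now $\lambda(u_1)=\lambda^+(\Phi)$ and $\lambda(u_0)=\lambda^-(\Phi)$. Put $\lambda_0=\lambda(u_1)$. We must show that $\lambda(u_0)=\lambda_0$. Note that $\zeta$ and $A_0B_0=\zeta^{-1}s_{u_0}s_{u_1}^{-1}$ fix both $w$ and $\Phi$, hence fix $\lambda_0$.

\medskip
\noindent\textit{Step 3: further reflections fixing $\lambda_0$.} Let $K=\la A_1,B_{-1}\ra$. We claim that for all $g\in K$,
$$\la gu_{-1},w\ra=2,\qquad\la gu_1,w\ra=3,\qquad\lambda(gu_{-1})=\lambda(gu_1)=\lambda_0 .$$
By \eqref{step}, each of the first two equalities implies the other. When they hold, $gu_{-1}$ and $gu_1$ both have sign $-1$ and are orthogonal to $gu_0$, so they have the same label by (R1) or (R2). Since $A_1$ fixes $u_1$ and $B_{-1}$ fixes $u_{-1}$, the claim follows from \eqref{values} by induction on word length. In particular $K\cap U_w$ fixes $\lambda_0$.

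Let $\tau={\rm diag}(1,\omega,\omega)$ and $v_j=\tau u_j\in P$. Conjugation by $\tau$ sends $A_j$ to $A_{j+1}$ and $B_j$ to $B_{j-1}$. Thus $A_{j+1}$ and $B_{j-1}$ fix $v_j$, and \eqref{lantern} gives
\begin{equation}\label{Cj}
C_j:=A_{j+1}B_{j-1}=\zeta^{-1}s_{v_j}s_{v_{j+1}}^{-1}.
\end{equation}
Let $\ell$ be the line of $\widehat P$ orthogonal to $v_0$. The unit vectors of $\ell$ which lie in $P$ form one class $\mathcal C$, containing $v_{\pm1}$. By Lemma \ref{line}(2), $K$ is generated by the $s_p$ with $p$ in the other two classes of $\ell$. It is transitive on $\mathcal C$, and normalized by $S_v$ for $v\in\mathcal C$.

We apply Lemma \ref{key} to $\lambda_0$ and the set $\E$ of null members of $\mathcal C$. For $e,e'\in\E$ we have $S_e^{-1}S_{e'}\in K\cap U_w$, which gives (i). For (ii), let $y\in M$ reduce to $w$ and let $y'\in P^*$ be its projection. As $\la z,w\ra\neq0$, the vector $\theta y'$ lies in $\widehat P$ and reduces to a non-zero multiple of $\theta^{-1}z$. The latter has norm $-\varphi^{-1}$ and is orthogonal to $P$ modulo $\p$. So the projection of $\theta y'$ to $\ell$ is non-zero modulo $\p$, and orthogonal to $v_1$ modulo $\p$. Lemma \ref{approx} gives $e\in\mathcal C$ with $\la e,\theta y'\ra\in\p^{t+1}$. Then $\la e,y\ra\in\p^t$, and in particular $e\in\E$.

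Thus $\E$ is non-empty, and $s_e$ fixes $\lambda_0$ for $e\in\E$. For every $v\in\mathcal C$, the element $\zeta^{-1}s_{v_0}s_v^{-1}$ is conjugate to $C_0$ in $K$. It lies in $K\cap U_w$, so it fixes $\lambda_0$. Taking $v\in\E$ shows that $s_{v_0}$ fixes $\lambda_0$. Hence $s_v$ fixes $\lambda_0$ for all $v\in\mathcal C$, and in particular for $v=v_{\pm1}$.

\medskip
\noindent\textit{Step 4: conclusion.} Put $\tilde u_j=A_0u_j$ and $D_j=A_0C_jA_0^{-1}$. By \eqref{Cj}, $D_j$ acts trivially modulo $\p$ on $\Omega$, so $D_j\in H\cap U_w$. Since $A_0$ fixes $v_{-1}$ and $B_0$ fixes $v_1$,
$$D_{-1}D_0=\zeta^{-2}\,s_{v_{-1}}\,(A_0B_0)\,s_{v_1}^{-1}\,(A_0B_0)^{-1}.$$
By Steps 2 and 3, this element fixes $\lambda_0$.

We have $\tilde u_0=u_0$ and $\tilde u_{-1}=\zeta^{-1}u_1$. So \eqref{values} and \eqref{step} give:
$$\begin{array}{c|ccccc}
j&-2&-1&0&1&2\\ \hline
\la\tilde u_j,w\ra&2&3&1&4&0\\
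\sgn(\tilde u_j)&-1&-1&1&1&0
\end{array}$$
By (R1), $\lambda(\tilde u_{-2})=\lambda(\tilde u_{-1})=\lambda_0$ and $\lambda(\tilde u_2)=\lambda(\tilde u_1)=\lambda(u_0)$. The vector $D_j\tilde u_{j-1}=A_0A_{j+1}u_{j-1}$ has the same sign as $\tilde u_{j-1}$, and is orthogonal to $A_0A_{j+1}u_j=\zeta^{-1}\tilde u_{j+2}$. Using (R2) and (R3) for $j=-1$, and (R1) for $j=0$, we find
\begin{align*}
D_{-1}\lambda_0&=\lambda(D_{-1}\tilde u_{-2})=\mu(\tilde u_1)=\mu(\tilde u_0)=\lambda(\tilde u_{-1})=\lambda_0,\\
D_0\lambda_0&=\lambda(D_0\tilde u_{-1})=\lambda(\tilde u_2)=\lambda(u_0).
\end{align*}
As $D_{-1}$ and $D_{-1}D_0$ fix $\lambda_0$, so does $D_0$. Therefore $\lambda(u_0)=\lambda_0$.
\end{proof}

This completes the proofs of Proposition \ref{extend}, Theorem \ref{transport} and Theorem \ref{main}.

\section{Groups generated by complex and real reflections}
Let $L=\OO^{n+1}$ with the form \eqref{form} and the canonical basis $(x;e_1,\dots,e_n)$. Then $\Gamma_n={\rm U}(L)$, and $W=W(L)$ is normal in $\Gamma_n$. Let $T$ be the transposition of $e_1$ and $e_2$, a complex reflection of order $2$.

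\subsection{Complex reflections}
\begin{thm}\label{complex}
For all $n\geqslant2$, the group $W$ has index $2$ in $\Gamma_n$, and $\Gamma_n=\la W,T\ra$. Any two distinct mirrors of unit vectors of $L$ are orthogonal or disjoint.
\end{thm}

\begin{proof}
Let $J_c$ multiply $x$ by the root of unity $c$ and fix the $e_i$. By Theorem \ref{main}, $\Gamma_n$ is generated by $W$ and the stabilizer of the canonical frame. So it is generated by $W$, the $J_c$ and conjugates of $T$.

Let $\Pi$ be the plane spanned by $x,e_1,e_2$. By \eqref{lantern}, $W$ contains the scalar $\zeta$ on $\Pi$, hence contains $J_\zeta$. By Lemma \ref{line}(1), the stabilizer in $W\cap{\rm U}(\Pi)$ of a vertex of $\G(\Pi)$ is transitive on the adjacent vertices. Since $\G(\Pi)$ is connected and contains a pentagon, $W\cap{\rm U}(\Pi)$ is transitive on oriented edges. So it contains an element exchanging the vertices $e_1$ and $e_2$, and therefore $T\in W\la J_{-1}\ra$. It follows that $\Gamma_n=W\la J_{-1}\ra$.

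The spinor norm of the reduction modulo $\p$ is trivial on $W$. It is non-trivial on $T$, a reflection in a vector of norm $2$, as $2$ is not a square in $\F_5$. So the index is $2$ and $T\notin W$. The assertion about mirrors is \eqref{orth}.
\end{proof}

A theorem of Armstrong \cite{Ar} says that the quotient of a simply connected, locally compact metric space by a discontinuous group is simply connected, provided the group is generated by elements with fixed points. We obtain:

\begin{cor}
For all $n\geqslant2$, the underlying space of the compact ball quotient ${\rm P}\Gamma_n\backslash\HCn$ is simply connected.
\end{cor}

\subsection{Real reflections}
Let $\widehat\Gamma_n$ be the group of isometries of $\HCn$ induced by the linear and antilinear automorphisms of $L$. It is discrete and cocompact, and contains ${\rm P}\Gamma_n$ with index $2$.

\begin{thm}\label{real}
For all $n\geqslant2$, the group $\widehat\Gamma_n$ is generated by real reflections.
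\end{thm}

\begin{proof}
Let $u$ be a unit vector of $L$. By Corollary \ref{inframe} it belongs to an orthogonal basis of $L$. Let $\sigma$ be complex conjugation of the coordinates in that basis. Both $\sigma$ and $S_u\sigma$ are antilinear involutions of $L$, so they induce real reflections in $\widehat\Gamma_n$, and $S_u=(S_u\sigma)\sigma$. Similarly $T=(T\sigma_0)\sigma_0$, where $\sigma_0$ is conjugation in the canonical basis. By Theorem \ref{complex}, the subgroup generated by real reflections contains ${\rm P}\Gamma_n$. It also contains $\sigma_0$, so it is all of $\widehat\Gamma_n$.
\end{proof}

\vspace{.3cm}
\noindent{\bf Question:} Is $\Q(\zeta)$ the only CM field over which cocompact arithmetic complex reflection groups exist in arbitrarily large dimension?

\begin{thebibliography}{BHC}

\bibitem[A1]{A1} D. Allcock; {\sl New complex- and quaternion-hyperbolic reflection groups}. Duke Math. J. {\bf 103} (2000), 303--333.

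\bibitem[A2]{A2} D. Allcock; {\sl The Leech lattice and complex hyperbolic reflections}. Invent. Math. {\bf 140} (2000), 283--301.

\bibitem[Ar]{Ar} M.A. Armstrong; {\sl The fundamental group of the orbit space of a discontinuous group}. Proc. Cambridge Philos. Soc. {\bf 64} (1968), 299--301.

\bibitem[BM]{BM} T. Basak, J. McCammond; {\sl Lorentzian lattices from graphs}. Preprint 2026, {\tt arXiv:2611.35602}.

\bibitem[Be]{Be} M. Belolipetsky; {\sl Arithmetic hyperbolic reflection groups}. Bull. Amer. Math. Soc. {\bf 53} (2016), 437--475.

\bibitem[BHC]{BHC} A. Borel, Harish-Chandra; {\sl Arithmetic subgroups of algebraic groups}. Ann. of Math. {\bf 75} (1962), 485--535.

\bibitem[Bu]{Bu} V.O. Bugaenko; {\sl Groups of automorphisms of unimodular hyperbolic quadratic forms over the ring $\Z[(\sqrt5+1)/2]$}. Moscow Univ. Math. Bull. {\bf 39} (1984), 6--14.

\bibitem[CHL]{CHL} W. Couwenberg, G. Heckman, E. Looijenga; {\sl Geometric structures on the complement of a projective arrangement}. Publ. Math. IHES {\bf 101} (2005), 69--161.

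\bibitem[DM]{DM} P. Deligne, G.D. Mostow; {\sl Monodromy of hypergeometric functions and non-lattice integral monodromy}. Publ. Math. IHES {\bf 63} (1986), 5--89.

\bibitem[De]{De} M. Deraux; {\sl Forgetful maps between Deligne--Mostow ball quotients}. Geom. Dedicata {\bf 150} (2011), 377--389.

\bibitem[DPP]{DPP} M. Deraux, J.R. Parker, J. Paupert; {\sl New non-arithmetic complex hyperbolic lattices}. Invent. Math. {\bf 203} (2016), 681--771.

\bibitem[F]{F} D. Fisher; {\sl Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions}. {\tt arXiv:2003.02956}.

\bibitem[GF]{GF} O. de Gaay Fortman; {\sl Hyperbolic geometry and real moduli of five points on the line}. {\tt arXiv:2111.06381}.

\bibitem[G]{G} W.M. Goldman; Complex Hyperbolic Geometry. Oxford University Press, 1999.

\bibitem[K1]{K1} M. Kapovich; {\sl On normal subgroups in the fundamental groups of complex surfaces}. {\tt arXiv:math/9808085}.

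\bibitem[K2]{K2} M. Kapovich; {\sl Lectures on complex hyperbolic Kleinian groups}. {\tt arXiv:1911.12806}.

\bibitem[Kn]{Kn} M. Kneser; {\sl Klassenzahlen definiter quadratischer Formen}. Arch. Math. {\bf 8} (1957), 241--250.

\bibitem[M]{M} G.D. Mostow; {\sl On a remarkable class of polyhedra in complex hyperbolic space}. Pacific J. Math. {\bf 86} (1980), 171--276.

\bibitem[OM]{OM} O.T. O'Meara; Introduction to Quadratic Forms. Grundlehren Math. Wiss. 117, Springer, 1963.

\bibitem[PW]{PW} J. Paupert, P. Will; {\sl Real reflections, commutators and cross-ratios in complex hyperbolic space}. Groups Geom. Dyn. {\bf 11} (2017), 311--352.

\bibitem[Sh]{Sh} G. Shimura; {\sl On purely transcendental fields of automorphic functions of several variables}. Osaka J. Math. {\bf 1} (1964), 1--14.

\bibitem[V]{V} E.B. Vinberg; {\sl The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}. Trudy Moskov. Mat. Obshch. {\bf 47} (1984), 68--102.

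\end{thebibliography}
\end{document}
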